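\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pit}{\pi_{1}^{\rm t}}

\newtheorem*{homconj}{Weak Hom-version Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
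\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The weak Hom-version conjecture for affine curves]{The weak Hom-version conjecture for affine hyperbolic curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak Hom-version conjecture of Hu, Yang and Zong for every type $(g,n)$ with $n\geq 1$, in every characteristic $p>0$, and at all points of the moduli space. Namely, there is an open continuous homomorphism between the tame fundamental groups of two affine hyperbolic curves of the same type if and only if the second curve is a specialization of the first. In particular, Tamagawa's weak Isom-version conjecture holds for all affine hyperbolic curves, and the Zariski topology of their moduli space is determined by the finite quotients of tame fundamental groups.
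\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Tame fundamental groups and moduli of curves}

\subsubsection{}
Fix a prime number $p$ and integers $g,n\geq 0$ with $2g+n-2>0$. Let $M_{g,n,\F_p}$ be the coarse moduli space over $\F_p$ of smooth projective curves of genus $g$ with $n$ unordered marked points. A point $q\in M_{g,n,\F_p}$, closed or not, defines a pointed curve over an algebraic closure of $k(q)$. We write $\pit(q)$ for the tame fundamental group of the complement of its marked points.

If $q_2\in\overline{\{q_1\}}$, Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA} gives a surjection $\pit(q_1)\twoheadrightarrow\pit(q_2)$. Z. Hu, Y. Yang and R. Zong \cite{HYZ} conjectured the converse.

\begin{homconj}
For $q_1,q_2\in M_{g,n,\F_p}$, an open continuous homomorphism $\pit(q_1)\to\pit(q_2)$ exists if and only if $q_2\in\overline{\{q_1\}}$.
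\end{homconj}

\noindent
This contains the \emph{weak Isom-version conjecture} of A. Tamagawa \cite[Conjecture 2.2]{T1}, according to which $\pit(q_1)\cong\pit(q_2)$ only if $q_1=q_2$.

\subsubsection{}
Tamagawa proved his conjecture when $g=0$ and $q_1$ is closed \cite[Theorem 0.2]{T2}. The main theorem of \cite{HYZ} is the weak Hom-version conjecture under the same hypotheses; it extends to the generic points of loci in genus $0$ on which some of the coordinates are constant \cite[Theorem 4.6]{HYZ}. The type $(1,1)$ was studied by A. Sarashina \cite{Sa}, and Yang developed a version of the problem for stable curves \cite{Y}. For general $(g,n)$, the work of F. Pop--M. Sa\"idi \cite{PS}, M. Raynaud \cite{R3} and Tamagawa \cite{T3} shows that only finitely many closed points have a given tame fundamental group.

\subsection{Main results}

\subsubsection{}
Our main result removes both the restriction on the genus and the restriction on $q_1$ (see Theorem \ref{thm-final}).

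\begin{theorem}\label{thm-main}
The Weak Hom-version Conjecture holds for every $p$, every type $(g,n)$ with $n\geq1$, and all points $q_1,q_2\in M_{g,n,\F_p}$.
\end{theorem}

For a finite group $G$, let $U_G\subseteq M_{g,n,\F_p}$ be the set of points $q$ such that $G$ is a quotient of $\pit(q)$.

\begin{corollary}\label{cor-main}
Suppose $n\geq 1$.
\begin{enumerate}
\item Let $q_1\in M_{g,n,\F_p}$ and $q_2\in M_{g',n',\F_p}$. Then $\pit(q_1)\cong\pit(q_2)$ if and only if $(g,n)=(g',n')$ and $q_1=q_2$.
\item The sets $U_G$ form a basis of the Zariski topology of $M_{g,n,\F_p}$.
\end{enumerate}
\end{corollary}

We do not prove the conjecture for $n=0$. Ramification at marked points is used in an essential way in Theorems \ref{thm-slope} and \ref{thm-linear}.

\subsubsection{}
We now compare our proof with those of \cite{T2} and \cite{HYZ}. These first recover the inertia subgroups and their field structures, and we take that result from \cite{HYZ}. They then detect linear equations among the coordinates of marked points on $\PP^1$ by means of cyclic coverings. In higher genus such coordinates are not available. We use representations of large dimension instead, in three steps.
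\begin{itemize}
\item[(1)] A semisimple mod $p$ representation defines a parabolic bundle $V$, and with it a bundle $B(V)$ of locally exact differentials. We show that if $B(V)$ has no subsheaf of large slope on the second curve, then it has none on the first (Theorem \ref{thm-slope}).
\item[(2)] We apply this to representations induced from finite Heisenberg groups, whose bundles see all the line bundles of a Prym variety at once. It follows that the existence of certain special linear systems passes from the first curve to the second (Theorem \ref{thm-linear}).
\item[(3)] We encode all the polynomial equations over $\F_p$ satisfied by a secant space of the first curve in the commutators of a finite $p$-group. The corresponding covering of the second curve has a special linear system only if one of its own secant spaces contains a solution of these equations (Proposition \ref{pro-secant}).
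\end{itemize}
A dimension count on a Hilbert scheme then produces the specialization.

Several ingredients are borrowed. The bundles $B(V)$ and the counting of torsion points on theta divisors are due to Raynaud \cite{R1} and Tamagawa \cite{T2}. The filtration in Lemma \ref{lem-filt} is the one used in \cite{JRXY} and \cite{Su} to prove the stability of Frobenius direct images. The use of Hrushovski's theorem to find periodic points and periodic bundles follows \cite{Fak} and \cite{DM}. Bundles attached to theta groups were used by Raynaud \cite{R1}, \cite{R2} to construct bundles without theta divisor and non-ordinary coverings.

\subsection{Structure of the present paper}
Section \ref{sec-pre} fixes the setting. The three steps above are carried out in Sections \ref{sec-slope}, \ref{sec-linear} and \ref{sec-secant}. The main results are proved in Section \ref{sec-main}.

\section{Preliminaries}\label{sec-pre}

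\subsection{Coverings}

\subsubsection{\bf Settings}\label{settings}
Suppose $n\geq1$. Let $q_1\in M_{g,n,\F_p}$ be arbitrary and let $q_2$ be \emph{closed}. Let $k_i$ be an algebraic closure of $k(q_i)$, and put $\F:=k_2=\overline\F_p$. Write $X_i^\circ$ for the pointed curve over $k_i$ defined by $q_i$, and $\Pi_i:=\pit(q_i)$. We fix an open continuous homomorphism $\phi:\Pi_1\to\Pi_2$. Recall that each inertia subgroup of $\Pi_i$ is canonically isomorphic to $\varprojlim_{p\nmid N}\mu_N(k_i)$.

\begin{theorem}[{\cite[Lemma 4.1, Theorem 3.18, Proposition 3.19]{HYZ}}]\label{thm-hyz}
The map $\phi$ is surjective. Every inertia subgroup of $\Pi_2$ is the isomorphic image of an inertia subgroup of $\Pi_1$, and this isomorphism is induced by an isomorphism between the algebraic closures of $\F_p$ in $k_1$ and $k_2$.
\end{theorem}

See also \cite[Theorems 4.11 and 4.13]{Y}.

\subsubsection{}\label{coverings}
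By a \emph{covering} $X$ we mean an open subgroup $\Pi_X\subseteq\Pi_2$. It defines a pointed curve $X_2$ over $k_2$, and $\phi^{-1}(\Pi_X)$ defines a pointed curve $X_1$ over $k_1$. We say that a statement holds \emph{on side $i$} if it holds for the curves with index $i$.

By Theorem \ref{thm-hyz}, $\phi$ identifies the marked points of $X_1$ and $X_2$, with their ramification indices. Hence $X_1$ and $X_2$ have the same type $(g_X,n_X)$. The field isomorphism of Theorem \ref{thm-hyz} does not depend on the marked point, since the kernel of the map from the direct sum of the inertia groups to the abelianized fundamental group is the diagonal. We use it to regard $\F$ as a subfield of $k_1$.

Let $\ell\neq p$ be a prime and $S$ a set of marked points. Then $\phi$ identifies the pro-$\ell$ fundamental groups of $X_1\setminus S$ and $X_2\setminus S$, being a surjection between isomorphic finitely generated profinite groups. If $g_X\geq1$, the resulting identification of the groups $H^1(X_i,\Z_\ell(1))$ preserves the Weil pairing. Indeed, it preserves cup products, and the class of a marked point in $H^2(X_i,\Z_\ell(1))$ is, up to a universal sign, that of the central extension by its inertia group.

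\subsection{Parabolic bundles}

\subsubsection{}
Let $X$ be a smooth projective curve over an algebraically closed field of characteristic $p$, with function field $K$, and let $S$ be a finite set of closed points. A \emph{parabolic bundle} on $(X,S)$ is a finite-dimensional $K$-vector space $V$, together with a vector bundle $[V]$ with generic fiber $V$ and, for each $x\in S$, a valuation of the form
$$v_x\Big(\sum f_\mu e_\mu\Big)=\min_\mu\,(\mathrm{ord}_xf_\mu+\beta_\mu).$$
Here $(e_\mu)$ is a basis of $[V]_x$, and the $\beta_\mu\in[0,1)\cap\Q$ are the \emph{weights} at $x$. Outside $S$ the weights are $0$. We write $w(V)$ for the sum of all weights and put $\deg V:=\deg[V]+w(V)$.

Subspaces and quotients of $V$ inherit parabolic structures. The basis $(e_\mu)$ can be chosen to contain a basis of a given subspace, so $w$ and $\deg$ are additive. A linear bijection which does not decrease valuations does not decrease the degree. For a $\Q$-divisor $\alpha$, we obtain $V(\alpha)$ by adding $\alpha_x$ to $v_x$. Under pull-back by a finite morphism, the valuations of the $e_\mu$ are multiplied by the ramification index $e_y$. On a direct image we put $v_x:=\min_y v_y/e_y$ for $x\in S$.

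\subsubsection{}\label{defB}
Let $\Fr$ be the absolute Frobenius of $X$. We put $V_j:=\Fr^{j*}V$, so that $V=V_0\subseteq V_1\subseteq\cdots$ as groups, and
$$B^r(V):=\Fr^r_*[V_r]/[V],\qquad B(V):=B^1(V),\qquad \psi(V):=w(V)-w(V_1).$$
The vector bundle $B^r(V)$ has an increasing filtration with graded pieces $\Fr^j_*B(V_j)$, $0\leq j<r$. Since $\Fr_*$ preserves the Euler characteristic $\chi$,
\begin{equation}\label{eq-chi}
\chi(B(V))=\deg[V_1]-\deg[V]=(p-1)\deg V+\psi(V).
\end{equation}
The construction $B^r$ commutes with \'etale pull-backs, with direct images under tame coverings, and with tensor products by ordinary vector bundles. Moreover, $B(V(tx))\cong B(V)$ if $t\geq0$ is small, and also if $V$ has only zero weights at $x$ and $-1/p\leq t<1/p$. For $t<0$ this is the isomorphism $\Fr_*(\cO(-x))/\cO(-x)\cong\Fr_*\cO/\cO$.

\subsection{Ordinary representations}

\subsubsection{}\label{reps}
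Let $X$ be a covering. A \emph{representation} $\rho$ is a continuous finite-dimensional representation of $\Pi_X$ over $\F$. Choose a Galois covering $Y\to X$ with group $G$ which trivializes $\rho$. On each side, the $G$-invariants of $\rho\otimes_\F k_i(Y_i)$ form a parabolic bundle $V_\rho$ of degree $0$. Its weights are determined by the action of inertia, so they are the same on both sides. This construction respects tensor products, takes induction to direct image, and satisfies $\Fr^*V_\rho=V_{\rho^{(p)}}$.

The pull-back of $V_\rho$ to $Y$ is trivial. Hence all its subspaces have degree $\leq0$, and if $\rho$ is irreducible, the non-zero proper ones have degree $\leq-1/\#G$. Conversely, suppose that a parabolic bundle $V$ on $X_2$ has non-zero weights only at marked points and satisfies $V_r\cong V$ for some $r>0$. Then $V$ is of the form $V_\rho$. This is the theorem of Lange--Stuhler \cite{LS}, applied on a tame Galois covering which makes the weights integral.

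By the Artin--Schreier sequence on the tame stack $[Y_i/G]$, the space $H^1(\pit(X_i),\rho)\otimes_\F k_i$ is the part of $H^1(X_i,[V_\rho])$ on which a suitable power of Frobenius is bijective. Here $\pit(X_i)$ is the tame fundamental group of the pointed curve. We call $\rho$ \emph{ordinary on side $i$} if this part is everything. If $\rho$ has no invariants, we have the following two facts.
\begin{itemize}
\item $\rho$ is ordinary if and only if $H^0(B(\Fr^{j*}V_\rho))=0$ for all $j\geq0$.
\item If $\rho$ is ordinary on side $2$, then it is ordinary on side $1$, and $H^1(\Pi_X,\rho)\otimes k_i=H^1(X_i,[V_\rho])$ for $i=1,2$.
\end{itemize}
The first follows from the definition of $B$. The second holds because inflation along $\phi$ is injective, while $h^1([V_\rho])$ is the same on both sides by Riemann--Roch.

\subsubsection{}
The next two lemmas are the counting argument of \cite{R1} and \cite{T2}.

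\begin{lemma}\label{lem-count}
Let $W$ be a closed subset of dimension $d$ of a component of $\Pic(X_i)$. For $p\nmid N$, every coset of $\Pic^0(X_i)[N]$ contains $O(N^{2d})$ points of $W$, where the constant depends only on $W$.
\end{lemma}

\begin{proof}
A coset is a fiber of multiplication by $N$. It is therefore cut out by divisors numerically equivalent to $N^2$ times a fixed very ample divisor, and B\'ezout's theorem applies.
\end{proof}

Let $x\neq x'$ be marked points of $X$ and $e\neq p$ a prime. Let $\Omega_e(x,x')$ be the set of characters of $\Pi_X$ of order $e$ with weights $1/e$ at $x$, $1-1/e$ at $x'$, and $0$ elsewhere. By Kummer theory it is a torsor under $\Pic^0(X_i)[e]$.

\begin{lemma}\label{lem-ord}
Suppose $g_X\geq1$, and fix a finite group of unramified characters $\eta$. For all $\lambda\in\Omega_e(x,x')$ outside a proportion $O(1/e)$, all the characters $\lambda^a\eta$ with $0<a<e$ are ordinary on both sides.
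\end{lemma}

\begin{proof}
We work on side $2$. The bundle $L:=[V_{\lambda^a\eta}]$ has degree $-1$, and $B(V_{\lambda^a\eta})=L\otimes(\Fr_*\cO(D)/\cO)$, where $D$ is one of the $p$ effective divisors of degree $p-1$ supported on $\{x,x'\}$. By \cite[Theorem 2.5]{T2}, this bundle has no sections for $L$ outside a divisor of $\Pic^{-1}$. By Lemma \ref{lem-count}, each pair $(a,\eta)$ excludes a proportion $O(e^{-2})$ of the $\lambda$. The set of characters $\lambda^a\eta$ is stable under $p$th powers, so the lemma follows.
\end{proof}

\section{Comparison of slopes via surjections}\label{sec-slope}

The purpose of this section is to prove Theorem \ref{thm-slope}. The main idea is as follows. When there are few marked points compared with the genus, a subsheaf of $B^r(V)$ with large $\chi$ is close to one built from a decreasing chain of subspaces of the $V_j$. This allows us to continue one given Frobenius step to a periodic sequence of steps for which $B^r$ is semistable. A general twist of that sequence is an ordinary representation.

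\subsection{Subsheaves of Frobenius direct images}

\subsubsection{}
Let $V$ be a parabolic bundle on $(X,S)$. In this subsection $g$ denotes the genus of $X$, and $s:=\#S$. Let $q=p^t$ with $t\geq1$, and let $T$ be a subspace of $\Fr^t_*V$, that is, a $K^q$-subspace of $V$. Choose a separating element $z\in K$ and put $\xi:=1\otimes z-z\otimes1$. Each element of $K\otimes_{K^q}V$ is uniquely of the form $\sum_{i<q}\xi^i(1\otimes v_i)$. Let $G_i=G_i(T)\subseteq V$ be the space of the coefficients $v_i$ of those elements of $K\otimes_{K^q}T$ for which $v_0=\dots=v_{i-1}=0$. We put $r_i:=\dim G_i$, so that $\sum r_i=\dim T$.

\begin{lemma}\label{lem-filt}\
\begin{enumerate}
\item $G_0=KT$, and $G_{q-1}$ is the largest $K$-subspace of $T$. We have $G_i\subseteq G_{i'}$ if each $p$-adic digit of $i'$ is at most the corresponding digit of $i$.
\item $q\deg T\leq\sum_i\big(\deg G_i+ir_i(2g-2+s)\big)$.
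\item $\sum_{i\geq0}(\frac{q-1}{2}-i)r_i\geq\frac q4(r_0-r_{q-1})$ and $\sum_{i\geq1}(\frac q2-i)r_i\geq\frac12(r_1-r_{q-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The description of $G_{q-1}$ follows from $\xi^{q-1}=\sum_a z^{q-1-a}\otimes z^a$. The Hasse derivatives of order $a<q$, acting on the first factor, preserve $K\otimes T$ and send $\xi^i$ to $\pm\binom ia\xi^{i-a}$. Lucas' theorem gives the inclusions.

(2) Take for $z$ a uniformizer at $x\in S$. The valuation of $\Fr^{t*}\Fr^t_*V$ at $x$ is defined by the basis $z^{-a}\otimes z^ae_\mu$, with weights $\beta_\mu$. It is therefore also defined by the basis $(\xi/z)^ie_\mu$. Thus the $\xi$-adic filtration has graded pieces $V\otimes\Omega_X(S)^{\otimes i}$. The $i$th graded piece of $\Fr^{t*}T$ maps bijectively to $G_i\otimes\Omega_X(S)^{\otimes i}$ without decreasing valuations.

(3) By (1), $i\mapsto r_i$ is a sum of indicator functions of sets $A$ which are closed under lowering the digits $i_k$. Write $\frac{q-1}2-i=\sum_kp^k(\frac{p-1}2-i_k)$. On a line along which only $i_k$ varies, $A$ is an initial segment. Its contribution to the $k$th term is non-negative, and is at least $p^k(p-1)/2$ if the segment is non-empty and proper. Suppose that $A$ is non-empty and proper, and let $k$ be the largest index on which membership in $A$ depends. Then at least $p^{t-1-k}$ lines are cut properly, so the total is at least $q/4$. There are $r_0-r_{q-1}$ such sets $A$.

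For the second inequality, treat the $i$ of each $p$-adic valuation $v$ separately. For these, $1\leq i_v\leq p-1$ and $\frac q2-i=p^v(\frac p2-i_v)+\sum_{k>v}p^k(\frac{p-1}2-i_k)$. As before, all contributions are non-negative. That of $v=0$ is a positive element of $\frac12\Z$ if $1\in A$ and $q-1\notin A$.
\end{proof}

\subsubsection{}
Let $\cS$ be a subsheaf of $\Fr^a_*B^t(V)$, where $a\geq0$. The generic fiber of its $j$th graded piece is a subgroup of $V_{j+1}/V_j$. Let $E_j\subseteq V_j$ be the largest subspace such that this subgroup contains $\Fr^*E_j/E_j$. For $1\leq j<t$ we put
$$\kappa_j:=\dim E_j/(E_j\cap\Fr^*E_{j-1}).$$

\begin{lemma}\label{lem-short}
There is a constant $c_0\geq1$, depending only on $p$, with the following property. Suppose that $g-1\geq c_0s>0$ and that all subspaces of all $V_j$ have degree $\leq0$.
\begin{enumerate}
\item If $t=1$, then $\chi(\cS)\leq\psi(E_0)-\frac{g-1}{2p}$ or $\chi(\cS)\leq\chi(B(E_0))=\psi(E_0)+(p-1)\deg E_0$.
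\item If $t=2$, then $\chi(\cS)\leq\psi(E_0)+\psi(E_1)-3s\kappa_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\cS$ is saturated. All implied constants depend only on $p$. Note that $|\psi(E')-\psi(E)|\leq s\dim E'/E$ for $E\subseteq E'$.

{\bf Step 1}: Two estimates for $a=0$.

Let $T$, with $V\subseteq T\subseteq V_t$, be the inverse image of the generic fiber of $\cS$. Apply Lemma \ref{lem-filt} to $T\subseteq\Fr^t_*V_t$, and put $\delta:=r_1-r_{q-1}$. We have $G_0=V_t$, $\deg G_i\leq0$, and $\chi([T])=\deg T-w(T)-(g-1)\dim T$. Hence
\begin{equation}\label{eq-basic}
\chi(\cS)\leq\Psi(T/V)-\frac{g-1}{q}\delta,\qquad\text{where }\ \Psi(U):=\frac s2\dim U-w(U).
\end{equation}
The function $\Psi$ is additive and satisfies $|\Psi(U)|\leq s\dim U$. It is unchanged by $\Fr_*$, which replaces a weight $\beta$ by the weights $(\beta+k)/p$, $0\leq k<p$. In particular $\Psi(\Fr_*\Fr^*E/E)=\psi(E)$.

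Let $\partial=d/dz$ act on $V_t=\Fr^*V_{t-1}$ through the canonical connection. Then $G_1=K\cdot\partial T$. Let $G^{(b)}$ be the space of $v$ such that $v,\partial v,\dots,\partial^bv\in G_{q-1}$. The map $\partial^{b+1}:G^{(b)}\to G_1/G_{q-1}$ is $K$-linear with kernel $G^{(b+1)}$. Since $\partial^p=0$, the space $G^{(p-1)}$ is horizontal, so it equals $\Fr^*E'$ for some $E'\subseteq V_{t-1}$. Thus
\begin{equation}\label{eq-core}
\Fr^*E'\subseteq T,\qquad \Fr^*E'\subseteq\Fr^*E_{t-1}\subseteq G_1,\qquad\dim G_1/\Fr^*E'\leq p\delta.
\end{equation}
Moreover, $\partial$ embeds $T/((T\cap V_{t-1})+\Fr^*E')$ in $G_1/\Fr^*E'$. So this quotient of $T$ has dimension $O(\delta)$.

{\bf Step 2}: Proof of (1) for $a=0$.

By Step 1, $V+\Fr^*E_0$ has codimension $O(\delta)$ in $T$. If $\delta=0$, then $\cS=B(E_0)$. Otherwise \eqref{eq-basic} gives $\chi(\cS)\leq\psi(E_0)+O(s)\delta-(g-1)\delta/p$, which is enough for large $c_0$.

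{\bf Step 3}: Each of (1), (2) for $a=0$ implies the same assertion for all $a$.

Apply Lemma \ref{lem-filt} to $\cS\subseteq\Fr^a_*B^t(V)$, regarding $B^t(V)$ as a bundle without marked points. Let $\cS'$ be one of the resulting subbundles $[G_i]$ with the largest $\chi$, and let $d:=r_0-r_{p^a-1}$. Parts (2) and (3) of that lemma give
$$\chi(\cS)\leq\chi(\cS')-(g-1)d/2.$$
The generic fibers of $\cS$ and $\cS'$ both lie between $G_{p^a-1}$ and $G_0$. The condition $v\in E_j$ says that the $p^2$ elements $z^k\otimes v$, $k<p^2$, lie in the $j$th graded piece. So the spaces $E_j$ attached to $\cS$ and $\cS'$ lie between two subspaces whose dimensions differ by $O(d)$. If $d=0$ they agree. Otherwise $\psi(E_j)$ and $s\kappa_1$ change by $O(sd)$, and the total change is at most $(g-1)d/4$ for large $c_0$. In particular, (1) is proved.

{\bf Step 4}: Proof of (2) for $a=0$.

Let $T':=T\cap V_1$, and let $\delta'$ be the invariant of Step 1 for $T'$. The space $E'$ of \eqref{eq-core} is a $K$-subspace of $V_1$ contained in $T'$, hence in $G_1(T')$. Therefore $E:=E'\cap\Fr^*E_0$ has codimension $O(\delta')$ in $E'$ and codimension $O(\delta+\delta')$ in $E_1$. In particular $\kappa_1=O(\delta+\delta')$.

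By Step 1, $T^\circ:=V+\Fr^*E_0+\Fr^*E$ has codimension $O(\delta+\delta')$ in $T$. The parabolic bundle $T^\circ/V$ is an extension of $\Fr_*(\Fr_*\Fr^*E/E)$ by $\Fr_*\Fr^*E_0/E_0$, since both embed isometrically in the corresponding $V_{j+1}/V_j$. So $\Psi(T^\circ/V)=\psi(E_0)+\psi(E)$, and \eqref{eq-basic} gives
$$\chi(\cS)\leq\psi(E_0)+\psi(E_1)+O(s)(\delta+\delta')-(g-1)\delta/p^2.$$
Applying the estimate of Step 2 to the first graded piece, and (1) to the second, we also get
$$\chi(\cS)\leq\psi(E_0)+\psi(E_1)-(g-1)\delta'/2p.$$
The average of these two inequalities gives (2) for large $c_0$.
\end{proof}

\begin{lemma}\label{lem-long}
In the situation of Lemma \ref{lem-short}, suppose that all non-zero proper subspaces of all $V_j$ have degree $\leq-\epsilon$, where $0<\epsilon\leq1/2p$. Then, for every $t$,
$$\chi(\cS)\leq\sum_{j=0}^{t-1}\psi(E_j)-s\sum_{j=1}^{t-1}\kappa_j-\frac\epsilon3\,\#\{j\ |\ E_j\neq0,V_j\}.$$
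\end{lemma}

\begin{proof}
Cut the filtration of $B^t(V)$ in three ways: into single steps, and in the two ways into consecutive pairs, with single steps left over at the ends. Each adjacent pair occurs exactly once. Apply Lemma \ref{lem-short} to all the pieces of $\cS$ and average the three bounds.
\end{proof}

\subsection{The comparison theorem}

\subsubsection{}
We put $c:=12c_0$. We write $\mu_{\max}$ and $\mu_{\min}$ for the largest and smallest Harder--Narasimhan slopes.

\begin{theorem}\label{thm-slope}
Let $X$ be a covering and $S_0$ a non-empty set of marked points with $\min(g_X-1,n_X)\geq c\,\#S_0$. Let $\rho$ be a semisimple representation unramified outside $S_0$, and $\alpha$ a $\Q$-divisor of degree $0$ supported on $S_0$. If
$$\mu_{\max}\big(B(V_\rho(\alpha))\big)\leq g_X-1+\frac1{p+1}$$
holds on side $2$, then it holds on side $1$.
\end{theorem}

\begin{proof}
{\bf Step 1}: Reductions.

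Pass to a cyclic \'etale covering of degree $p+1$. Then add to $\alpha$ the divisor $-x_0+\frac1{2p}(x_1+\dots+x_{2p})$, where the $x_i$ are new marked points. By \ref{defB} this twists $B$ by $\cO(-x_0)$. The inequality now says that \emph{all subsheaves of $B(V_\rho(\alpha))$ have $\chi\leq0$}. After enlarging $S_0$ accordingly, $u:=\#S_0+1$ satisfies $\min(g_X-1,n_X)\geq4c_0u$. The representation is still semisimple, so we may assume that it is irreducible.

{\bf Step 2}: A periodic system of weights.

Let $r\geq4$ be large and sufficiently divisible, so that $\rho$, $X_2$ and its marked points are defined over $\F_q$, where $q:=p^r$. Round the coefficients of $\alpha$ up to multiples of $1/(q-1)$. Restore degree $0$ by a coefficient in $[-1/p,0]$ at one further marked point. Call the result $\alpha'$.

Next choose $3u$ further marked points, and a subset $\Sigma$ of $u$ of them. Put $s_0=s_1=s_r=u$ and $s_j=2u$ for $2\leq j<r$. For these $3u$ points $x$ and for $0\leq j<r$, choose digits $d_{x,j}\in\{0,\dots,p-1\}$ with
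$$\sum_xd_{x,j}=ps_j-s_{j+1}.$$
This is possible because the right side lies in $[0,3u(p-1)]$. We require the digits with $j=0$ to be supported on $\Sigma$, and those with $j=2$ outside $\Sigma$. Let $\beta_x\in[0,1)$ have the purely periodic base $p$ expansion $0.\overline{d_{x,0}\cdots d_{x,r-1}}$. Write $\langle\cdot\rangle$ for the fractional part. Then $\sum_x\langle p^j\beta_x\rangle=s_j$, as both sides are periodic solutions of the same recursion. We put
$$\beta:=\alpha'+\sum_x\beta_xx-\Sigma,\qquad V:=V_\rho(\beta).$$
The divisor $\beta$ has degree $0$, and $(q-1)\beta$ is integral. Its coefficients outside $S_0$ lie in $[-1/p,1/p)$. So $B(V)\cong B(V_\rho(\alpha))$ on both sides, by \ref{defB}.

The weights of $V$ are supported on $s=4u$ points. For a subquotient $E$ of $V_j$, put $\tilde w(E):=w(E)-2u\dim E$. By construction $|\tilde w(E)|\leq u\dim E$, and
\begin{equation}\label{eq-sign}
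\tilde w(E)\leq0\ \text{ for }j\in\{0,1,r\},\qquad\tilde w(E)\geq0\ \text{ for }2\leq j<r.
\end{equation}

{\bf Step 3}: For large $r$, the bundle $B^r(V)$ is semistable on side $2$.

Since $V_r=V((q-1)\beta)$, we have $\chi(B^r(V))=0$. Let $\cS$ be a subsheaf; we must show $\chi(\cS)\leq0$. By \ref{reps}, Lemma \ref{lem-long} applies with an $\epsilon$ independent of $r$. Put $\kappa:=\sum_j\kappa_j$. We have $\dim E_j\leq\dim E_{j-1}+\kappa_j$ and $\psi(E_j)=\tilde w(E_j)-\tilde w(\Fr^*E_j)$. By \eqref{eq-sign}, $\tilde w(E_j)-\tilde w(\Fr^*E_{j-1})\leq u\kappa_j$ for $2\leq j<r$. Hence
\begin{equation}\label{eq-tele}
\sum_{j=1}^{r-1}\psi(E_j)\leq\tilde w(E_1)+u(\kappa-\kappa_1)-\tilde w(\Fr^*E_{r-1}).
\end{equation}

Suppose first that $E_j=0$ for some $j\geq1$. Then $\dim E_{r-1}\leq\kappa-\kappa_1$, so the right side of \eqref{eq-tele} is at most $2u(\kappa-\kappa_1)$. By Lemma \ref{lem-long}, the image of $\cS$ in $\Fr_*B^{r-1}(V_1)$ has $\chi\leq0$. By the hypothesis on side $2$, so does $\cS\cap B(V)$.

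Suppose next that $E_j=V_j$ for some $j\geq1$. Then $E_0$ and $E_1$ have codimension at most $\kappa$. By \eqref{eq-sign},
$$\tilde w(E_0)\leq\tilde w(V)+u\kappa,\qquad\tilde w(E_1)-\tilde w(\Fr^*E_0)\leq u\kappa,\qquad\tilde w(\Fr^*E_{r-1})\geq\tilde w(V_r)=\tilde w(V).$$
Thus $\sum_{j\geq0}\psi(E_j)\leq3u\kappa$, and Lemma \ref{lem-long} gives $\chi(\cS)\leq0$.

In the remaining case, Lemma \ref{lem-long} and \eqref{eq-tele} give $\chi(\cS)\leq4u\dim\rho-\epsilon(r-1)/3$. This is negative for large $r$.

{\bf Step 4}: A periodic twist.

By Faltings' criterion (\cite[Theorem I.2]{Fal}, see also \cite{Se}), semistability implies that $H^0(B^r(V)\otimes W)=H^1(B^r(V)\otimes W)=0$ for some non-zero vector bundle $W$ on $X_2$. Necessarily $\deg W=0$. The vanishing then holds on a dense open subset $\cU$ of the moduli space of stable bundles of that rank and of degree $0$. Shrinking $\cU$, we may assume that it is defined over $\F_q$.

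Frobenius pull-back is a dominant rational map on this moduli space \cite[Theorem A.6]{O}. (This can also be seen at a sum of general line bundles $L_i$. By \cite[Th\'eor\`eme 4.1.1]{R1}, the map of versal deformation spaces is bijective on the tangent directions $H^1(L_i\otimes L_j^{-1})$, $i\neq j$. It is finite on the deformations which remain direct sums, so it is finite.) Hence pull-back by the geometric $q$-Frobenius of $X_2$, followed by the twist by $\cO((q-1)\beta)$, is a dominant rational self-map of $\cU$ defined over $\F_q$.

By Hrushovski's theorem \cite[Theorem 0.1]{V}, the graph of a dominant rational self-map of an irreducible variety over $\F_q$ meets the graph of every sufficiently large power of Frobenius. So our map sends some $W\in\cU(\F)$ to a Galois conjugate of $W$. The operation
$$W\longmapsto(\Fr^{r*}W)((q-1)\beta)$$
differs from our map by a Galois conjugation. It therefore permutes the finitely many conjugates of $W$, all of which lie in $\cU$. Consequently $W(\beta)$ is periodic under $\Fr^{r*}$, and $W(\beta)=V_\tau$ for a representation $\tau$.

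Inertia at a point of $\Sigma$ acts on $\rho\otimes\tau$ by a non-trivial scalar, so $\rho\otimes\tau$ has no invariants. By the definition of $\cU$, every iterate of $\Fr^{r*}$ is injective on $H^1([V]\otimes W)$. Thus $\rho\otimes\tau$ is ordinary on side $2$, and hence on side $1$. On side $1$ we have $V_\tau=W'(\beta)$ for a vector bundle $W'$ of degree $0$, and we obtain $H^0(B(V)\otimes W')=0$. By Riemann--Roch, $B(V)$ has no subsheaf with $\chi>0$ on side $1$.
\end{proof}

\section{Comparison of linear systems via surjections}\label{sec-linear}

In this section we prove Theorem \ref{thm-linear}. The main idea is as follows. A line bundle with a section of small degree has an unstable direct image under a covering with many branch points. Such a line bundle need not come from a representation. However, there are representations whose bundles have approximately the largest slope occurring in a whole family of line bundles.

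\subsection{Heisenberg representations}

\subsubsection{}
We begin with a lemma on families.

\begin{lemma}\label{lem-limit}
Let $X$ be a smooth projective curve, $A$ a projective variety with an ample line bundle $\Theta$, and $\cG$ a vector bundle on $X\times A$. Put $\cG_{(N)}:=\pr_{X*}(\cG\otimes\Theta^N)$. Then
$$\lim_{N\to\infty}\mu_{\min}(\cG_{(N)})=\inf_{a\in A}\mu_{\min}(\cG_a).$$
\end{lemma}

\begin{proof}
For each closed point $a$, the bundle $\cG_{(N)}$ surjects onto $\cG_a$ when $N$ is large. This gives the upper bound.

Let $\mu$ be smaller than the infimum. By semicontinuity, $\mu_{\min}(\cG_a)>\mu$ also at non-closed points $a$. Let $\cQ_N$ be the part of slopes $\leq\mu$ in the Harder--Narasimhan filtration of $\cG_{(N)}$. The kernels of $\cG_{(N)}\to\cQ_N$ form a graded module over $\bigoplus H^0(\Theta^N)$. So there is a coherent quotient $\cQ$ of $\cG$ with $\cQ_N=\pr_{X*}(\cQ\otimes\Theta^N)$ for large $N$.

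Suppose $\cQ\neq0$, and let $d$ be the dimension of the image of its support in $A$. For large $N$, the number $\deg\cQ_N-\mu\,\mathrm{rk}\,\cQ_N$ is a polynomial in $N$ of degree at most $d$. By asymptotic Riemann--Roch on $A$, its coefficient of $N^d$ is a positive combination of the values of $\deg-\mu\,\mathrm{rk}$ on the sheaves $\fm_a^i\cQ/\fm_a^{i+1}\cQ$ on $X\otimes k(a)$. Here $a$ runs over the generic points of dimension $d$ of the image. These sheaves are quotients of direct sums of copies of $\cG_a$, so the coefficient is positive. This contradicts the definition of $\cQ_N$.
\end{proof}

\subsubsection{}
Let $f:Y\to Y_0$ be a cyclic \'etale covering of prime degree $\ell\neq p$, with $g_{Y_0}\geq2$. On each side, let $A\subseteq\Pic^0(Y)$ be the identity component of the kernel of the norm $\Nm_f$. Let $\Theta$ be a line bundle defining the restriction to $A$ of the principal polarization, and $\mathcal P$ a Poincar\'e bundle on $Y\times A$. We put
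$$\cE_N:=\big(\pr_{Y*}(\mathcal P^{-1}\otimes\Theta^N)\big)^\vee.$$

\begin{lemma}\label{lem-heis}
Let $y_0$ be a marked point of $Y$. For every large power $N$ of $\ell$, there is a representation $\cH$ of $\Pi_Y$, with image an $\ell$-group, such that on each side
$$V_\cH\cong\cE_N\otimes L_0(-\epsilon_Ny_0)$$
for some line bundle $L_0$ of degree $0$. The number $\epsilon_N$ is the same on both sides and tends to $0$.
\end{lemma}

\begin{proof}
The kernel $A\cap f^*\Pic^0(Y_0)$ of the polarization $\Theta$ is killed by $\ell$. So the kernel $A_N$ of $\varphi_{\Theta^N}:A\to\widehat A$ is an $\ell$-group. The bundle $\cE_N^\vee$ is the pull-back, under a morphism $Y\to\widehat A$, of the Fourier--Mukai transform of $\Theta^N$. The pull-back of this transform by $\varphi_{\Theta^N}$ is $H^0(\Theta^N)\otimes\Theta^{-N}$ \cite[Proposition 3.11]{Muk}, with descent datum given by the theta group. Hence $\PP(\cE_N)$ is the projective bundle associated with an irreducible projective representation of $A_N$. This projective representation is determined by its commutator pairing.

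Let $\Lambda:=T_\ell A$, the kernel of the trace $H^1(Y,\Z_\ell(1))\to H^1(Y_0,\Z_\ell(1))$. Equip it with $N$ times the Weil pairing, and put $\Lambda^\vee:=\mathrm{Hom}(\Lambda,\Z_\ell(1))$. Then $A_N=\Lambda^\vee/\Lambda$. Up to universal signs, the map $\pi_1(Y)\to A_N$ and the commutator pairing are the natural ones \cite[\S23]{Mum}. By \ref{coverings}, $\phi$ respects these data. So the projective representations on the two sides correspond to each other.

Their dimension is a power of $\ell$, so the inverse image of their image in the special linear group is an $\ell$-group. The pro-$\ell$ fundamental group of $Y\setminus\{y_0\}$ is free. We may therefore lift to a linear representation $\cH$, unramified outside $y_0$, on which inertia at $y_0$ acts by scalars. On each side $V_\cH$ has the stated form, with $\epsilon_N$ equal to the slope of $\cE_N$. This slope tends to $0$, because $\chi(\cE_N^\vee)/\mathrm{rk}\,\cE_N\to\chi(\cO_Y)$ by asymptotic Riemann--Roch on $A$. Its values on the two sides are congruent modulo $\Z$, since the weights agree. So they are equal for large $N$.
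\end{proof}

\subsection{The comparison theorem}

\subsubsection{}
For a $\Q$-divisor $D$, let $\nu(D)$ be the number of its non-integral coefficients.

\begin{theorem}\label{thm-linear}
Let $\pi_0:Y_0\to X_0$ be a Galois covering whose group $G\neq1$ is generated by its inertia subgroups. Suppose that the number $b_0$ of branch points satisfies $\min(g_{X_0}-1,n_{X_0})\geq3cb_0$. Let $j\geq1$, and let $Q$ be a set of marked points of $Y_0$ with $0<\#Q<j\,\#G$.

Suppose that on side $1$ there is a divisor $D$ of degree $j$ on $X_0$ with $H^0(Y_0,\pi_0^*D-Q)\neq0$. Then on side $2$ there is a $\Q$-divisor $D'$ on $X_0$ such that $\pi_0^*D'$ is integral,
$$H^0(Y_0,\pi_0^*D'-Q)\neq0,\qquad\text{and}\qquad\deg D'+\nu(D')/p^2\leq j.$$
\end{theorem}

\begin{proof}
Let $\ell$ be a prime which is large in terms of $p$, $j$ and $\#G$. Let $X\to X_0$ be a cyclic \'etale covering of degree $\ell$, and put $Y:=Y_0\times_{X_0}X$. Write $\pi:Y\to X$ and $f:Y\to Y_0$ for the projections. The branch locus $R$ of $\pi$ has $b:=\ell b_0$ points.

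{\bf Step 1}: A family of bundles.

Choose a set $\widetilde Q\subseteq Y$ which consists of $p+1$ points over each point of $Q$ and maps injectively to $X$. On side $2$, choose $L$ with $L^{p+1}\cong\cO(-\widetilde Q)$. Since $\ell\nmid p+1$, we can modify $L$ by a $(p+1)$-torsion bundle from $Y_0$ so that $\Nm_fL\cong\cO(-Q)$. There is a character $\lambda$ with $V_\lambda=L(\frac1{p+1}\widetilde Q)$, and we use the same formula to define $L$ on side $1$. The bundle $(\Nm_fL)(Q)$ is attached to the composite of $\lambda$ with the transfer from $\Pi_{Y_0}$. Hence $\Nm_fL\cong\cO(-Q)$ on both sides.

Choose distinct marked points $x_0,x_1,\dots,x_b,x_\infty$ outside $R\cup\pi(\widetilde Q)$, and put
$$\alpha:=-\frac1pR+\Big(j+\frac1p\Big)x_\infty+\frac{b-1-pj}{pb}(x_1+\dots+x_b).$$
Then $\deg\alpha=0$, and the coefficients at $x_1,\dots,x_b$ lie in $(0,1/p)$. By \eqref{eq-chi},
$$\theta:=\psi(\cO(\alpha))=\sum_x(\lfloor p\alpha_x\rfloor-\lfloor\alpha_x\rfloor)=(p-1)j+1.$$
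For $L'$ in the coset $L+A$, we put $\cG_{L'}:=B((\pi_*L')(\alpha))=\pi_*\big(L'\otimes B(\cO(\pi^*\alpha))\big)$.

{\bf Step 2}: On side $1$, some $\cG_{L'}$ has $\mu_{\max}\geq g_X-1+\frac1{p-1}$.

Lift $D$ to a divisor $\widetilde D$ on $X$ with push-forward $D$. Similarly, lift a member of $|\pi_0^*D-Q|$ to an effective divisor $Z$ on $Y$. The bundle $L':=\cO(Z-\pi^*\widetilde D)$ has norm $\cO(-Q)$. The group $\ker(\Nm_f)/A$ consists of the classes of $\tau y-y$, where $\tau\in\Gal(Y/Y_0)$ and $y$ is any given point. Since $\deg Z>0$, we can move one point of $Z$ in its fiber so that $L'\in L+A$. The section defined by $Z$ gives an inclusion $B(\cO(\alpha-\widetilde D))\subseteq\cG_{L'}$. This subsheaf has rank $p-1$ and $\chi=\theta-(p-1)j=1$.

{\bf Step 3}: On side $2$, some $\cG_{L'}$ has a subsheaf with $\chi>0$.

Take $\cH$ as in Lemma \ref{lem-heis}, with $y_0$ over $x_0$, and put
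$$\rho:=\mathrm{Ind}_{\Pi_Y}^{\Pi_X}\Big(\lambda\otimes\bigotimes_{\gamma\in G}\gamma^*\cH\Big),\qquad\alpha_N:=\alpha+\epsilon_N(x_0-x_1).$$
We claim that $\rho$ is semisimple. The representation in parentheses has image of order prime to $p$, so it is a sum of irreducible ones. Away from $\pi^{-1}(x_0)$, each summand is ramified exactly on $\widetilde Q$. Its stabilizer in $G$ therefore fixes the points of $\widetilde Q$, and has order prime to $p$. Induction to the stabilizer preserves semisimplicity. By Clifford theory, further induction to $\Pi_X$ preserves irreducibility. This proves the claim.

Put $\cE:=\bigotimes_\gamma\gamma^*\cE_N$. We have $\bigotimes_\gamma\gamma^*V_\cH=\cE\otimes\pi^*\big((\Nm_\pi L_0)(-\epsilon_Nx_0)\big)$. The weights $\frac1{p+1}$ on $\widetilde Q$ and the small change of $\alpha$ at $x_1$ do not affect the lattices which define $B$. So for large $N$, on both sides,
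$$B(V_\rho(\alpha_N))\cong\pi_*\big(\cE\otimes L\otimes B(\cO(\pi^*\alpha))\big)\otimes\Nm_\pi L_0.$$
Consider on $X\times A^G$ the family of bundles $\cG_{L'}^\vee$, where $L'=L\otimes\bigotimes_\gamma\gamma^*\mathcal P_{a_\gamma}$. As $A$ is stable under $G$, these $L'$ run through $L+A$. By the K\"unneth formula and duality for $\pi$, the dual of the direct image above is the bundle that Lemma \ref{lem-limit} attaches to this family and to $\Theta^{\boxtimes G}$. Therefore, on both sides,
$$\lim_N\mu_{\max}\big(B(V_\rho(\alpha_N))\big)=\sup_{L'\in L+A}\mu_{\max}(\cG_{L'}).$$
The ramification of $\rho$ and the support of $\alpha_N$ involve at most $3b$ marked points, so Theorem \ref{thm-slope} applies. Together with Step 2, it shows that the supremum exceeds $g_X-1$ on side $2$.

{\bf Step 4}: The subsheaf comes from a line.

We now work on side $2$, with $L'$ as in Step 3. Since $\pi^*\pi_*L'=\bigoplus_\gamma\gamma^*L'$ and $\deg L'<0$, Lemma \ref{lem-short} applies to $(\pi_*L')(\alpha)$. For a subspace $E\subseteq\pi_*L'$, the number $\psi(E(\alpha))$ is the sum of the values of $t\mapsto\langle t\rangle-\langle pt\rangle$ at the weights of $E(\alpha)$. On $\mathbb R/\Z$ this function has its unique maximum at $-1/p$. If $E$ has a non-zero weight at $b_E$ points, it follows that
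$$\psi(E(\alpha))\leq\theta\,\#G-b_E/(p\,\#G).$$
For large $\ell$ we have $(g_X-1)/2p>\theta\,\#G$. So Lemma \ref{lem-short} (1) gives a subspace $E$ with $\chi(B(E(\alpha)))>0$. By \eqref{eq-chi}, both $b_E$ and $-\deg E$ are bounded independently of $\ell$.

We claim that $\dim E=1$. Consider the subbundle $\pi^*E\subseteq\bigoplus_\gamma\gamma^*L'$. Its Pl\"ucker coordinates are sections of line bundles whose degrees are bounded above independently of $\ell$. An inertia element $\tau\neq1$ of $G$ fixes $\ell$ points of $Y$ with distinct images in $X$. Let $y$ be one of them such that $E$ has only zero weights at $\pi(y)$. Then $\pi^*E$ is generated near $y$ by sections of $\pi_*L'$, so the coordinates with indices $\gamma$ and $\gamma\tau$ agree on its fiber at $y$. Thus a Pl\"ucker coordinate involving both indices has at least $\ell-b_E$ zeros, and vanishes identically. This means that these two coordinates are linearly dependent on the generic fiber of $\pi^*E$. By equivariance no coordinate is zero. As the elements $\tau$ generate $G$, all coordinates are proportional, which proves the claim.

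{\bf Step 5}: Conclusion.

Write $E=\cO(-D_1)$ with $D_1=\sum d_xx$. Then $\pi^*D_1$ is integral and $H^0(L'(\pi^*D_1))\neq0$. Put $u_x:=\lceil pd_x\rceil$. Since $d_x$ is integral outside $R$, and $\alpha_x=-1/p$ on $R$, formula \eqref{eq-chi} gives
$$1\leq\chi(B(E(\alpha)))=\theta-\sum_x\big(u_x-\lfloor u_x/p\rfloor\big).$$
If $p\mid u_x$, we increase $d_x$ to $u_x/p$; the term of $x$ is then $(p-1)d_x$. Otherwise the term of $x$ is at least $(p-1)d_x+1/p$. After this change we have $\deg D_1+\nu(D_1)/p^2\leq j$. Let $D'$ be the push-forward of $D_1$ to $X_0$. The norm of a non-zero section of $L'(\pi^*D_1)$ is a non-zero section of $\cO(\pi_0^*D'-Q)$.
\end{proof}

\section{Specializations of secant spaces}\label{sec-secant}

In this section we prove Proposition \ref{pro-secant}. We often use the same letter for a divisor and its pull-backs.

\subsection{The statement}

\subsubsection{\bf Settings}\label{sett-secant}
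Let $t\geq2$ be an integer larger than the transcendence degree of $k_1$ over $\F_p$. Choose a prime $\ell>p^2t^2$, and put
$$\Delta:=(\Z/\ell\Z)^t,\qquad j:=t\ell,\qquad J:=p^2j.$$
Note that $\#\Delta>J$. Let $\ell_0>J$ be a prime which does not divide the order of the group of automorphisms of $X_2^\circ$ preserving the set of marked points.

\begin{lemma}\label{lem-C}
There is a Galois covering $C\to X^\circ$, with group an $\ell_0$-group and ramified over every marked point, such that $\min(g_C-1,n_C)\geq12c+3J$ and the gonality of $C_2$ exceeds $J$.
\end{lemma}

\begin{proof}
Inertia subgroups have infinite index in the pro-$\ell_0$ quotient of $\Pi_2$. So there is a Galois $\ell_0$-covering $C'$ with $n_{C'}$ as large as we wish. Let $C\to C'$ be the maximal abelian covering of exponent $\ell_0$. It has a cyclic subcovering $C''\to C'$ ramified over all marked points, and $g_{C''}=\ell_0g_{C'}+(\ell_0-1)(n_{C'}/2-1)$. A morphism $C''\to\PP^1$ of degree $d\leq J<\ell_0$ does not factor through $C'$. Castelnuovo's inequality then gives $g_{C''}\leq\ell_0g_{C'}+(\ell_0-1)(d-1)$, which is impossible if $n_{C'}>2J$. Finally, gonality does not decrease in coverings.
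\end{proof}

Fix such a $C$, and an \'etale Galois covering $X\to C$ with group $\Delta$. Fix two marked points $c',c''$ of $C$. For a large prime $e>J$, we choose $\lambda\in\Omega_e(c',c'')$ such that, on both sides and for $0<a<e$:
\begin{itemize}
\item $\lambda^a\eta$ is ordinary for all characters $\eta$ of $\Delta$, so that $\lambda^a$ is ordinary on $X$;
\item $\Omega_C\otimes L_a^{-1}$ is very ample, where $L_a:=[V_{\lambda^a}]$.
\end{itemize}
This is possible by Lemmas \ref{lem-count} and \ref{lem-ord}, since the second condition only requires $L_a$ to avoid a closed subset of dimension at most $3$.

Let $Z\to X$ be the cyclic covering defined by $\lambda$, and $R\subseteq X$ its branch locus. Then $\#R=2\#\Delta$, and $L_a$ has degree $-\#\Delta$ on $X$. Let $H\subseteq H^1(\Pi_Z,\F_p)$ be the equivariant complement of the $\Gal(Z/X)$-invariants. By ordinariness,
$$H\otimes_{\F_p}k_i=\bigoplus_{0<a<e}H^1(X_i,L_a),\qquad i\in\{1,2\}.$$
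For an effective divisor $D$ on $X_i$, we define its \emph{secant space}
$$U(D):=\bigoplus_aU_a(D),\qquad U_a(D):=\ker\big(H^1(X_i,L_a)\to H^1(X_i,L_a(D))\big).$$
If $\deg D<\#\Delta$, then $\dim U_a(D)=\deg D$.

\begin{proposition}\label{pro-secant}
Let $D$ be an effective divisor of degree $j$ on $X_1$. There are a place $k_1\to\F\cup\{\infty\}$ and an effective divisor $\overline D$ of degree at most $j$ on $X_2$ such that the specialization of $U(D)$ is contained in $U(\overline D)$.
\end{proposition}

The place is allowed to induce a non-trivial automorphism of $\F$.

\subsection{Construction of a covering}

\subsubsection{}
We first turn the equations of $U(D)$ into linear algebra. Let $\cC$ be the closure of the point $U(D)$ in the Grassmannian of $H$ over $\F_p$.

\begin{lemma}\label{lem-lin}
There are a finite $\F_p[\Gal(Z/X)]$-module $\Xi$ and a submodule $\cK_0\subseteq\Xi\otimes H$ with the following properties, after extension of scalars.
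\begin{enumerate}
\item $\cK_0\cap(\Xi\otimes U(D))\neq0$.
\item $\cK_0\cap(\Xi\otimes U')=0$ for every subspace $U'\subseteq H\otimes\F$ which contains no member of $\cC(\F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU\subseteq H\otimes\cO_\cC$ be the tautological bundle. It is stable under $\Gal(Z/X)$, because $U(D)$ is. Put $\Xi:=H^0(\cC,\cU(d))^*$ and $\cK_0:=H^0(\cC,\cO(d))^*$. The natural pairing gives an equivariant map $\cK_0\to\Xi\otimes H$. The inverse image of $\Xi\otimes U'$ is dual to the cokernel of
$$H^0(\cU(d))\otimes U'^\perp\to H^0(\cO(d)).$$
For $U'=U(D)$, all sections in the image vanish at the point $U(D)$, so the cokernel is non-zero.

For $U'$ as in (2), the map $\cU\otimes U'^\perp\to\cO_\cC$ is surjective, so the cokernel vanishes for large $d$. For each $d$, the $U'$ with zero cokernel form an open subset of the union of the Grassmannians of $H$. For large $d$ these subsets increase with $d$, so they stabilize. Thus one $d$ works for all $U'$ as in (2). Taking $U'=0$ shows that $\cK_0\to\Xi\otimes H$ is injective.
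\end{proof}

\subsubsection{}
The dimension of $\Xi$ is not bounded in terms of $X$. We need a further covering whose cohomology has room for $\Xi$, but which has no new linear systems of small degree.

Let $m\geq e^2$ be a power of $e$ with $m>2\#\Delta$ and $m(g_X-1-j)-j\geq(j+2)\dim\Xi$. Choose a character $\lambda'$ of $\Pi_C$, unramified outside $\{c',c''\}$, with $\lambda'^{\,m/e}=\lambda$. It defines a cyclic covering $Z'\to X$ of degree $m$, which dominates $Z$ and is totally ramified over $R$. For each non-trivial character $\eta$ of $\Gal(Z'/X)$ we have $\deg[V_\eta]=-\#\Delta$.

Choose marked points $z,z'$ of $Z'$ over distinct points $x,x'\notin R$ of $X$. Let $\ell'$ be a large prime which is a primitive root modulo $m$, and let $\omega\in\Omega_{\ell'}(z,z')$. Let $Z''\to X$ be the Galois closure of the covering of $Z'$ defined by $\omega$, and put $\Gamma:=\Gal(Z''/X)$. The conjugates of $\omega$ have disjoint branch loci. So $\Gamma$ is an extension of $\Z/m\Z$ by $(\Z/\ell'\Z)^m$, and it is generated by its inertia subgroups.

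\begin{lemma}\label{lem-room}
For large $\ell'$, we can choose an ordinary $\omega$ such that the following holds on side $2$. For every line bundle $M$ of degree at most $J$ on $X$, we have $h^0(Z'',M)\leq1$, and $\Gamma$ acts on $H^0(Z'',M)$ by a character unramified outside $\{x,x'\}$.
\end{lemma}

\begin{proof}
Choose $\omega$ uniformly at random. By Lemma \ref{lem-ord} it is ordinary with probability tending to $1$. We have
$$H^0(Z'',M)=\bigoplus_aH^0(Z',[V_{\omega^a}]\otimes M),\qquad a\in\F_{\ell'}[\Gal(Z'/X)].$$
By the choice of $\ell'$, this group algebra is the product of the fields $\F_{\ell'}(\mu_{e^i})$ with $e^i\mid m$, each occurring once. Let $Z^{(i)}\to X$ be the subcovering of degree $e^i$. Call the \emph{level} of $a$ the largest $i$ for which its $i$th component is non-zero, and give $a=0$ level $0$. If $a$ has level $i$, then $\omega^a$ comes from a unique character $\omega_a$ of $\Pi_{Z^{(i)}}$ killed by $\ell'$. The summand of $a$ is then
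$$\bigoplus_\eta H^0(Z^{(i)},[V_{\omega_a}]\otimes[V_\eta]\otimes M),$$
where $\eta$ runs over the characters of $\Gal(Z'/Z^{(i)})$.

Suppose $i\geq1$. If this summand is non-zero for some $M$, then $[V_{\omega_a}]$ lies in one of finitely many closed subsets of $\Pic(Z^{(i)})$. These are independent of $\ell'$ and have dimension at most $Je^i+g_X$. On the other hand, $[V_{\omega_a}]$ is uniformly distributed in a coset of a subgroup of $\Pic^0(Z^{(i)})[\ell']$. That subgroup contains the whole $i$th isotypic component, whose dimension is at least $2(e^i-e^{i-1})(g_X-1)$. There are at most $\ell'^{\,e^i}$ elements of level $i$. By Lemma \ref{lem-count}, the probability that one of them contributes is $O(\ell'^{\,k})$, where
$$k=e^i+2(Je^i+g_X)-2(e^i-e^{i-1})(g_X-1).$$
Since $e\geq5$ and $g_X>3J$, we have $k<0$.

In level $0$, only $\eta=1$ can contribute, because $\#\Delta>J$. Suppose that two elements $a\neq a'$ contribute for the same $M$. Then $[V_{\omega_a}]\otimes[V_{\omega_{a'}}]^{-1}$ is a difference of two effective divisors of degree at most $J$. By Lemma \ref{lem-count}, this happens for some pair with probability $O(\ell'^{\,2+4J-2g_X})$, which tends to $0$. Finally, a single summand of level $0$ has dimension at most $1$, because the gonality of $X_2$ exceeds $J$.
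\end{proof}

Put $\F':=\F_p(\mu_{\ell'})$. Let $\bS$ be the $\F_p[\Gamma]$-module induced from $\F'$, on which $\Gal(Z''/Z')$ acts by $\omega^{-1}$. The conjugates of $\omega$ under $\Gal(Z'/X)\times\Gal(\F'/\F_p)$ are pairwise distinct, as their weights show. So $\omega^{-1}$ occurs exactly once in $\bS\otimes\F$. We put $h:=g_{Z'}-jm-j-1$. By the choice of $m$, we have $h\geq(j+2)\dim\Xi$.

\begin{lemma}\label{lem-avoid}
For large $\ell'$, there is a submodule $H'\cong\bS^{\oplus h}$ of $H^1(\Pi_{Z''},\F_p)$ with the following property on side $2$. If $D''$ is an effective $\Q$-divisor of degree at most $j$ on $X$ whose pull-back to $Z''$ is integral, then $H'\otimes\F\to H^1(Z'',\cO(D''))$ is injective.
\end{lemma}

\begin{proof}
The $\omega^{-1}$-eigenspace of $H^1(Z'',\cO)$ is $H^1(Z',[V_\omega])$, of dimension $g_{Z'}$. Since $\omega$ is ordinary, it has an $\F'$-structure. Its $\F'$-subspaces of dimension $h$ correspond to submodules $H'\cong\bS^{\oplus h}$. We have to find such a subspace which meets the kernel of
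$$H^1(Z',[V_\omega])\to H^1(Z',[V_\omega(D'')])$$
trivially for all $D''$, and whose conjugates do the same for the characters $\omega^{p^i}$.

Write $[V_\omega(D'')]=[V_\omega](D_1)$. Then $D_1$ is effective of degree at most $jm+1$. It differs from the pull-back of $\lfloor D''\rfloor$ by a divisor with bounded coefficients supported on the marked points. So $D_1$ lies in a family of dimension at most $j$ which is independent of $\ell'$. The kernels therefore lie in a closed cone of dimension at most $jm+j+1$. The degree of this cone is bounded independently of $\ell'$, since it belongs to a constructible family parametrized by $\Pic^{-1}(Z')$.

Consider the linear maps from $H^1(Z',[V_\omega])$ to $\F^{\,jm+j+1}$ whose kernel meets the cone outside $0$. They lie on a hypersurface of bounded degree. So they form a proportion $O(1/\#\F')$ of the $\F'$-rational maps. There are only $\log_p\#\F'$ conjugate conditions, so for large $\ell'$ some $\F'$-rational map satisfies all of them. Its kernel contains a subspace of dimension $h$.
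\end{proof}

\subsubsection{}
By the projection formula, $\bS\otimes\Xi\cong\bS^{\oplus\dim\Xi}$. We may therefore embed $(\bS\otimes\Xi)^{\oplus(j+2)}$ in $H'$. Put
$$\bH:=H\oplus H',\qquad\cK:=(\bS\otimes\cK_0)^{\oplus(j+2)}\subseteq H'\otimes H\subseteq\bH\otimes\bH.$$
Let $P$ be the set $\bH^*\times\cK^*$ with the group law
$$(a,v)(a',v')=(a+a',\ v+v'+(a\otimes a')|_\cK).$$
The commutator of $a\in H'^*$ and $a'\in H^*$ is $(a\otimes a')|_\cK$. So $\cK^*$ is central and is the Frattini subgroup of $P$. We put $G:=P\rtimes\Gamma$.

The submodule $\bH\subseteq H^1(\Pi_{Z''},\F_p)$ defines a surjection $\Pi_X\to\bH^*\rtimes\Gamma$. The maximal pro-$p$ quotient of $\Pi_{Z''}$ is free by Shafarevich's theorem, and $p\nmid\#\Gamma$. So this surjection lifts to $G$, and every lift is surjective. We obtain a Galois covering $\pi:Y\to X$ with group $G$, which is \'etale over $Z''$ and is branched over $R\cup\{x,x'\}$.

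The group $G$ is generated by its inertia subgroups. Indeed, they generate $\Gamma$, so the quotient of $G$ by them is a $p$-group. But $G$ has no quotient of order $p$, since $\bH^\Gamma=0$.

Let $\sigma$ generate the subgroup of index $e$ of an inertia subgroup over $R$, and let $Q\subseteq\pi^{-1}(R)$ be its set of fixed points. Then $0<\#Q\leq\#R\cdot\#G/m<\#G$. There are at most $4\#\Delta$ branch points. By Lemma \ref{lem-C}, the data $(\pi,Q,j)$ satisfy the standing assumptions of Theorem \ref{thm-linear}.

\subsection{Proof of Proposition \ref{pro-secant}}

\begin{proof}
{\bf Step 1}: On side $1$ we have $H^0(Y,\pi^*D-Q)\neq0$.

Put $\cS:=H^0(Y,\cO(D))$. The Hochschild--Serre sequence gives an injection $H^1(P,\cS)\hookrightarrow H^1(Z'',\cO(D))$. Hence $U:=U(D)$ lies in the kernel of $H^1(P,k_1)=\bH\otimes k_1\to H^1(P,\cS)$. Lifting $U$ to $(\cS/k_1)^P$ compatibly with $\Gamma$, we get a submodule $\cS_1\subseteq\cS$ which is an extension of $U$ by $k_1$. It gives an exact sequence
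$$0\to(\bH\otimes k_1)/U\to H^1(P,\cS_1)\to\bH\otimes U\xrightarrow{\ \cup\ }H^2(P,k_1).$$
By the definition of the group law, the cup product vanishes on $\cK$. By Lemma \ref{lem-lin} (1), the character $\omega^{-1}$ of $\Gal(Z''/Z')$ therefore occurs in $H^1(P,\cS_1)$ at least $h+j+2=g_{Z'}-jm+1$ times.

Suppose that $\omega^{-1}$ does not occur in $\cS$. Then the $\omega^{-1}$-eigenspace of $H^1(P,\cS_1)$ injects into that of $H^1(P,\cS)$, and hence into $H^1(Z',[V_\omega](D))$. Moreover $H^0(Z',[V_\omega](D))=0$, so the last space has dimension $g_{Z'}-jm$. This is a contradiction.

Thus $\omega^{-1}$ occurs in $\cS$. Since $\sigma$ does not fix this character, it acts non-trivially on a composition factor of $\cS$. So $\sigma s-s\neq0$ for some $s\in\cS$, and this section of $\pi^*\cO(D)$ vanishes on $Q$.

{\bf Step 2}: Passage to side $2$.

Let $D'$ be given by Theorem \ref{thm-linear}. Then $\deg\lceil D'\rceil\leq J$. Since $P$ is a $p$-group, $H^0(Z'',\cO(D'))=H^0(Y,\cO(D'))^P$ is non-zero. By Lemma \ref{lem-room}, it is a line. The divisor of a generator is the pull-back of an effective $\Q$-divisor $D''$ on $X$. We have $\deg D''=\deg D'$, and $D''-D'$ is integral outside $\{x,x'\}$. The effective divisor $D''+\lceil D'\rceil-D'$ is integral on $R$ and has degree at most $J<\#R$. So $R$ is not contained in the support of $D''$.

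From now on $\cS:=H^0(Y_2,\cO(D''))$. We have $\cS^P=\F\cdot1$, and $\cS$ contains a non-zero section vanishing on $Q$.

{\bf Step 3}: The element $\sigma$ acts non-trivially on $\cS$.

Suppose not. Then the normal closure $G'$ of $\sigma$ acts trivially. The inertia subgroups over $R$ are Sylow $e$-subgroups of $G$. So their intersections with $G'$ are Sylow subgroups of $G'$, and are conjugate in $G'$ to $\langle\sigma\rangle$. Hence $G'Q=\pi^{-1}(R)$, and our section vanishes on all of $\pi^{-1}(R)$. The sections with this property form a non-zero $P$-submodule, which must contain $1$. This contradicts the fact that $R$ is not contained in the support of $D''$.

{\bf Step 4}: The space $U':=\ker\big(\bH\otimes\F\to H^1(Z'',\cO(D''))\big)$ contains a member of $\cC(\F)$.

The modules $H$ and $H'$ have no common constituent. So $U'\subseteq H\otimes\F$, by Lemma \ref{lem-avoid}. The Hochschild--Serre sequence gives $(\cS/\F)^P\cong U'$. Let $\fm$ be the augmentation ideal of $\F[P]$, and let $\mathcal N$ be the associated graded module of the dual $\cS^*$ for the $\fm$-adic filtration. Then $\mathcal N$ is generated by a $G$-invariant vector $v$ of degree $0$, and $\mathcal N_1=U'^*$.

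The algebra $\mathrm{gr}\,\F[P]$ is generated by $\fm/\fm^2=\bH^*\otimes\F$. Commutators of these generators are central, and are the images of the corresponding commutators in $\cK^*\otimes\F$. The vector $v$ is killed by $H'^*$ and by the annihilator $U'^\perp\subseteq H^*\otimes\F$. So it is killed by the image of $H'^*\otimes U'^\perp$ in $\cK^*\otimes\F$. The annihilator of that image is $\cK\cap(H'\otimes U')$.

Suppose that $U'$ contains no member of $\cC(\F)$. By Lemma \ref{lem-lin} (2), this annihilator is zero. So all commutators kill $v$. Being central, they kill $\mathcal N$. Hence $\mathcal N$ is an equivariant quotient of $\mathrm{Sym}(U'^*)$, on which $\sigma$ acts trivially. As $\sigma$ has order prime to $p$, it acts trivially on $\cS$. This contradicts Step 3.

{\bf Step 5}: Conclusion.

Let $D''_Z$ be the pull-back of $D''$ to $Z$. Taking invariants under $\Gal(Z''/Z)$, we see that $U'$ is the kernel of $H\otimes\F\to H^1(Z,\cO(\lfloor D''_Z\rfloor))$. By Step 4,
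$$(e-1)j\leq\dim U'\leq e\deg D'.$$
Since $e>p^2j$, this gives $\deg D'>j-1/p^2$, and hence $\nu(D')=0$. So $D''$ is integral on $R$, and $U'=U(\overline D)$ for $\overline D:=\lfloor D''\rfloor$. Finally, by the extension theorem for places, every member of $\cC(\F)$ is the specialization of $U(D)$ under a place $k_1\to\F\cup\{\infty\}$.
\end{proof}

\section{Main theorems}\label{sec-main}

\subsection{Specialization of the curves}

\subsubsection{}
We keep the notation of \ref{settings} and \ref{sett-secant}. Let $\PP$ be the projective space of lines in $H^\Delta$, over $\F_p$. For $0<a<e$, the linear system $|\Omega_C\otimes L_a^{-1}|$ defines an embedding
$$\iota_a:C_i\hookrightarrow\PP_{k_i},\qquad y\mapsto\ker\big(H^1(C_i,L_a)\to H^1(C_i,L_a(y))\big).$$
All the images have the same Hilbert polynomial. Let $\mathcal Z\subseteq\PP$ be the union of the curves $\iota_a(C_2)$ and their conjugates over $\F_p$.

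\begin{lemma}\label{lem-points}
For any $c_1,\dots,c_t\in C_1(k_1)$, there is a place $k_1\to\F\cup\{\infty\}$ which specializes all the points $\iota_1(c_b)$ into $\mathcal Z$.
\end{lemma}

\begin{proof}
Let $\Delta_b$ be the $b$th factor of $\Delta$, and let $O_b\subseteq X_1$ be a $\Delta_b$-orbit over $c_b$. The $\Delta_b$-invariants of $U_1(O_b)$ form a line $u_b$. The operator $\mathrm{tr}:=\sum_{\tau\in\Delta}\tau$ maps it onto $\iota_1(c_b)$. Apply Proposition \ref{pro-secant} to $D:=\sum O_b$. The specialization $\overline u_b$ is a $\Delta_b$-invariant line in $U_a(\overline D)$. Here $a$ is determined by the action of the place on $\F$.

Since $2j<\#\Delta$, we have $U_a(D_1)\cap U_a(D_2)=U_a(\min(D_1,D_2))$ for effective divisors of degree at most $j$. So among such divisors there is a smallest one, $\overline D_b\leq\overline D$, with $\overline u_b\subseteq U_a(\overline D_b)$. By uniqueness, it is a non-empty sum of $\Delta_b$-orbits. Orbits of different factors have at most one point in common. If some $\overline D_b$ were a sum of two or more orbits, we would get
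$$\deg\overline D\geq(t+1)\ell-t(t-1)>j.$$
Thus each $\overline D_b$ is a single orbit, and $\mathrm{tr}(\overline u_b)$ is a point of $\iota_a(C_2)$. In particular it is non-zero. Since $\mathrm{tr}$ is defined over $\F_p$, this point is the specialization of $\iota_1(c_b)$.
\end{proof}

\subsubsection{}
We can now prove the main theorem when $q_2$ is closed.

\begin{theorem}\label{thm-final}
Suppose $n\geq1$. Let $q_1\in M_{g,n,\F_p}$ be arbitrary and $q_2\in M_{g,n,\F_p}$ closed. If there is an open continuous homomorphism $\pit(q_1)\to\pit(q_2)$, then $q_2\in\overline{\{q_1\}}$.
\end{theorem}

\begin{proof}
{\bf Step 1}: The curve $C_1$ specializes to $C_2$.

Let $T$ be the closure of the point $\iota_1(C_1)$ in the Hilbert scheme of $\PP$. Then $T$ is projective over $\F_p$, and $\dim T<t$. Let $\mathcal X\subseteq T\times\PP^t$ be the $t$-fold fiber power of the universal family, where $\PP^t$ denotes the $t$-fold product of $\PP$. Put $I:=\mathcal X\cap(T\times\mathcal Z^t)$.

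Suppose $\dim I<t$. Then there are $t$ hypersurface sections of $\mathcal X$, defined over $\F_p$, whose intersection does not meet $I$. This intersection meets the $t$-dimensional fiber $C_1^t$ in a $k_1$-point. No specialization of that point lies in $I$, which contradicts Lemma \ref{lem-points}.

Hence $\dim I\geq t>\dim T$, and some closed fiber of $I\to T$ is infinite. The corresponding subscheme of $\PP_\F$ contains a component of $\mathcal Z_\F$. The two have the same Hilbert polynomial, so they are equal. Choose a place which specializes $\iota_1(C_1)$ to this point of $T$, and compose it with a suitable automorphism of $\F$. We obtain a valuation ring $O\subseteq k_1$ with residue field $\F$, and a smooth projective curve $\mathcal Y$ over $O$ with generic fiber $C_1$ and special fiber $C_2$.

{\bf Step 2}: Descent to the original curves.

Put $G_0:=\Gal(C/X^\circ)$. Since $g_C\geq2$, the automorphism scheme of $\mathcal Y$ is finite and unramified. So the action of $G_0$ on $C_1$ extends to $\mathcal Y$, and identifies $G_0$ with a subgroup $G_0'\subseteq\mathrm{Aut}(C_2)$. The order of $G_0$ is prime to $p$. Hence $\mathcal Y/G_0$ is smooth, its formation commutes with base change, and the branch locus is \'etale over $O$. Thus $X_1^\circ$ specializes to $C_2/G_0'$, marked by its branch locus.

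On the other hand, $\Gal(C_2/X_2^\circ)$ is a Sylow $\ell_0$-subgroup of $\mathrm{Aut}(C_2)$. Otherwise its index in its normalizer would be divisible by $\ell_0$. Then $X_2^\circ$ would have an automorphism of order $\ell_0$ preserving the branch locus, which is the set of marked points. This is excluded by the choice of $\ell_0$. Since $G_0'$ has the same order, it is conjugate to $\Gal(C_2/X_2^\circ)$. Therefore $C_2/G_0'\cong X_2^\circ$ as curves with unordered marked points, and $q_2\in\overline{\{q_1\}}$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The ``if'' part is the specialization theorem. Conversely, suppose given an open continuous homomorphism $\pit(q_1)\to\pit(q_2)$. For each closed point $q\in\overline{\{q_2\}}$, compose it with a specialization map $\pit(q_2)\twoheadrightarrow\pit(q)$. Theorem \ref{thm-final} gives $q\in\overline{\{q_1\}}$. The closed points are dense in $\overline{\{q_2\}}$, so $q_2\in\overline{\{q_1\}}$.
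\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
(1) The tame fundamental group of a hyperbolic curve determines its type \cite[Theorem 0.1]{T2}. Now apply Theorem \ref{thm-main} in both directions.

(2) The sets $U_G$ are open \cite[Proposition 2.3]{HYZ}. Let $W$ be an open neighborhood of a point $q$, and let $\eta_1,\dots,\eta_r$ be the generic points of its complement. By Theorem \ref{thm-main}, $\pit(q)$ is not a quotient of $\pit(\eta_i)$. Since $\pit(\eta_i)$ is topologically finitely generated, a compactness argument gives a finite quotient $G_i$ of $\pit(q)$ which is not a quotient of $\pit(\eta_i)$. Choose a finite quotient $G$ of $\pit(q)$ which dominates all the $G_i$. The open set $U_G$ contains $q$ and none of the $\eta_i$, so it is contained in $W$.
\end{proof}

\begin{thebibliography}{JRXY}

\bibitem[DM]{DM} L. Ducrohet, V. B. Mehta, Density of vector bundles periodic under the action of Frobenius, \emph{Bull. Sci. Math.} {\bf 134} (2010), 454--460.

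\bibitem[Fak]{Fak} N. Fakhruddin, Questions on self maps of algebraic varieties, \emph{J. Ramanujan Math. Soc.} {\bf 18} (2003), 109--122.

\bibitem[Fal]{Fal} G. Faltings, Stable $G$-bundles and projective connections, \emph{J. Algebraic Geom.} {\bf 2} (1993), 507--568.

\bibitem[HYZ]{HYZ} Z. Hu, Y. Yang, R. Zong, Topological structures of moduli spaces of curves and anabelian geometry in positive characteristic, arXiv:2301.04864.

\bibitem[JRXY]{JRXY} K. Joshi, S. Ramanan, E. Z. Xia, J.-K. Yu, On vector bundles destabilized by Frobenius pull-back, \emph{Compos. Math.} {\bf 142} (2006), 616--630.

\bibitem[LS]{LS} H. Lange, U. Stuhler, Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe, \emph{Math. Z.} {\bf 156} (1977), 73--83.

\bibitem[Muk]{Muk} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, \emph{Nagoya Math. J.} {\bf 81} (1981), 153--175.

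\bibitem[Mum]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[O]{O} B. Osserman, The generalized Verschiebung map for curves of genus 2, \emph{Math. Ann.} {\bf 336} (2006), 963--986.

\bibitem[PS]{PS} F. Pop, M. Sa\"idi, On the specialization homomorphism of fundamental groups of curves in positive characteristic, in \emph{Galois groups and fundamental groups}, MSRI Publ. {\bf 41} (2003), 107--118.

\bibitem[R1]{R1} M. Raynaud, Sections des fibr\'es vectoriels sur une courbe, \emph{Bull. Soc. Math. France} {\bf 110} (1982), 103--125.

\bibitem[R2]{R2} M. Raynaud, Rev\^etements des courbes en caract\'eristique $p>0$ et ordinarit\'e, \emph{Compositio Math.} {\bf 123} (2000), 73--88.

\bibitem[R3]{R3} M. Raynaud, Sur le groupe fondamental d'une courbe compl\`ete en caract\'eristique $p>0$, \emph{Proc. Sympos. Pure Math.} {\bf 70} (2002), 335--351.

\bibitem[Sa]{Sa} A. Sarashina, Reconstruction of one-punctured elliptic curves in positive characteristic by their geometric fundamental groups, \emph{Manuscripta Math.} {\bf 163} (2020), 201--225.

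\bibitem[Se]{Se} C. S. Seshadri, Vector bundles on curves, \emph{Contemp. Math.} {\bf 153} (1993), 163--200.

\bibitem[SGA1]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[Su]{Su} X. Sun, Direct images of bundles under Frobenius morphism, \emph{Invent. Math.} {\bf 173} (2008), 427--447.

\bibitem[T1]{T1} A. Tamagawa, Fundamental groups and geometry of curves in positive characteristic, \emph{Proc. Sympos. Pure Math.} {\bf 70} (2002), 297--333.

\bibitem[T2]{T2} A. Tamagawa, On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$, in \emph{Galois groups and fundamental groups}, MSRI Publ. {\bf 41} (2003), 47--105.

\bibitem[T3]{T3} A. Tamagawa, Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, \emph{J. Algebraic Geom.} {\bf 13} (2004), 675--724.

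\bibitem[V]{V} Y. Varshavsky, Intersection of a correspondence with a graph of Frobenius, \emph{J. Algebraic Geom.} {\bf 27} (2018), 1--20.

\bibitem[Y]{Y} Y. Yang, Moduli spaces of fundamental groups of curves in positive characteristic I, arXiv:2010.01806.

\end{thebibliography}

\end{document}
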